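\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Jn}{J_{\rm near}}
\newcommand{\Jf}{J_{\rm far}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Stopping and screening of a point charge]{Stopping and screening of a point charge\\ for the Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
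A point charge moves through an infinite collisionless plasma with unscreened Coulomb interactions. We prove that solutions of finite free energy, of any size, relax in time average: the charge comes to rest, the electric field becomes static, and the plasma screens the charge. This holds for axisymmetric solutions around a class of equilibria which contains the Maxwellian, and without symmetry around heavy tailed equilibria such as the Poisson equilibrium. For a small repulsive charge and small energy, the limit is the Debye cloud.

The proof uses the fast particles of the plasma as a probe. They record the X-ray transform of the time derivative of the potential, and the free energy limits how much they can record.
\end{abstract}

\maketitle

\section{A point charge in a homogeneous plasma}

The subject of this article is the long time behavior of a point charge which travels through an unbounded three dimensional plasma. The plasma has distribution $f(t,x,v)\ge0$, it is neutralized by a fixed background of density one, and it is in a homogeneous equilibrium $\mu(v)$ at spatial infinity. The point particle has position $\xi(t)$, mass $m_c>0$ and charge $q\neq0$, where $q>0$ is the repulsive case. With $G(x)=1/(4\pi|x|)$, the equations are
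\begin{equation}\label{VP}
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\cE\cdot\nabla_vf=0,\qquad \cE=-\nabla\Phi,\qquad \Phi=\phi+qG(x-\xi(t)),\\
&-\Delta\phi=n:=\int_{\R^3}(f-\mu)\,dv,\qquad E=-\nabla\phi,\qquad m_c\ddot\xi=qE(t,\xi(t)).
\end{aligned}
\end{equation}
We write $e=|v|^2/2$ and assume that $\mu(v)=M(e)$, where $M\in C^2(\R)$ and
\begin{equation}\label{HypM}
M>0,\quad M'<0,\quad M(-\infty)=\infty,\quad \int\mu\,dv=1,\quad |M'(e)|\lesssim(1+e)^{-5/2}\ \text{ for }e\ge0.
\end{equation}
The values of $M$ for $e<0$ are just a convenient extension. Examples are the Maxwellian $(2\pi)^{-3/2}\exp(-|v|^2/2)$ and the Poisson equilibrium $\pi^{-2}(1+|v|^2)^{-2}$.

Plasma physics makes two basic predictions about \eqref{VP}. The charge should lose its kinetic energy to the plasma and \emph{stop}, and the plasma should then \emph{screen} it. Both are usually derived from the linearized equation. Our goal is to prove them for the nonlinear system, which is time reversible.

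\subsection{Main result}
We call $(f,\xi)$ \emph{axisymmetric} if $\xi(t)\in\R e_3$ and $f(t,Ox,Ov)=f(t,x,v)$ for all rotations $O$ about $e_3$. We first state the result in the most classical setting. Finite energy solutions are defined in Definition \ref{DefSol}, and the complete statement is Theorem \ref{ThmFull}.

\begin{theorem}\label{ThmRough}
Let $\mu$ be the Maxwellian and $q>0$. Let $\xi(0),\dot\xi(0)\in\R e_3$, and let $f_0\ge0$ be axisymmetric with $f_0-\mu\in C^1_c(\R^6)$. Then \eqref{VP} has a global axisymmetric finite energy solution with these data. Every such solution satisfies
\begin{equation}\label{Rate}
\sup_{t\ge0}\ \frac1T\int_t^{t+T}|\dot\xi(t')|\,dt'\le C(\log T)^{-1/10},\qquad T\ge2,
\end{equation}
for some constant $C$. Moreover, in time average the electric field near the charge becomes static, and the plasma screens the charge completely.
\end{theorem}

\begin{remark}
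\begin{enumerate}
\item Nothing is assumed small. The case $f_0=\mu$ is the textbook stopping problem: a charge is shot with arbitrary velocity into a plasma in equilibrium.
\item It follows that $\xi(t)/t\to0$, and that $\dot\xi(t)\to0$ along a set of times of density one. We do \emph{not} prove convergence along all times, nor uniqueness of solutions. The rate in \eqref{Rate} is presumably far from optimal.
\item The symmetry assumption is removed in Theorem \ref{ThmFull} for equilibria with heavy tails. For the Maxwellian we are not able to remove it.
\end{enumerate}
\end{remark}

\subsubsection{Prior work}
When $\mu=0$, global solutions with a repulsive point charge were constructed in \cite{DMS,MMP}. Their asymptotic behavior was first described by Pausader and Widmayer \cite{PW}, for small radial data. See \cite{PWY} for small data without symmetry and \cite{KW} for an attractive point mass. In these works the gas has finite mass and escapes to infinity.

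In the presence of a homogeneous plasma much less is known. Arroyo-Rabasa and Winter \cite{AW} constructed screened steady states around a charge at rest. The work closest to ours is by H\"ofer and Winter \cite{HW}. For the \emph{screened} Vlasov-Poisson system, they prove that a fast charge slows down according to the stopping power law, as long as its velocity remains large. Friction has also been derived for a body in a gas without self-interaction \cite{CMP} and for a particle coupled to a linear field \cite{BdB,FGS}.

Without a point charge, nonlinear Landau damping for small, smooth perturbations is known on the torus \cite{MV}. On $\R^3$ it is known with screening \cite{BMM}, and without screening near the Poisson equilibrium \cite{IPWW} and near the Maxwellian \cite{Max}. We know of no earlier result on the behavior of a moving charge in \eqref{VP} as $t\to\infty$, even for small data.

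\subsubsection{Our approach}
The works on small data follow all trajectories as perturbations of an integrable flow. For large solutions this is impossible in the bulk of the plasma, where particles may be trapped. We follow only particles of very large speed $\lambda$. For them every finite energy field is weak, and there is an unlimited supply of them. We make no use of the linearized system or of its dispersion relation.

Several ingredients come from elsewhere.
\begin{enumerate}
\item The free energy is the usual energy-Casimir functional, see \cite{Rein}.
\item Deducing relaxation from a bound on the radiated energy is the strategy of Komech, Spohn and Kunze \cite{KSK} for a particle coupled to a linear wave equation.
\item That high energy scattering determines the X-ray transform of a potential is classical in inverse scattering \cite{EW,Nov}.
\item Angular momentum was used to bound the density of axisymmetric solutions by Horst \cite{Horst}. Without symmetry we use instead Serre's compensated integrability \cite{Se1,Se2}, which also gives space-time density bounds in \cite{Wang}.
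\item The force on the charge is controlled by a virial estimate, as in \cite{DMS}.
\end{enumerate}
The main new step is to follow fast particles for very long times in a field which is essentially only known to be bounded in $L^2$.

\subsubsection{Remarks on the physical setup}
No screening is built into \eqref{VP}, the charge is not smeared, and the plasma is allowed to touch it. We construct solutions only for $q>0$, since for $q<0$ the integral giving the force on the charge need not converge absolutely. The relaxation mechanism itself does not depend on the sign of $q$, see Remark \ref{RemSign}.

\subsection{Overview and ideas of the proof}

\subsubsection{The free energy}
Smooth solutions conserve
\begin{equation}\label{Free}
\cF=\iint\eta(f,v)\,dxdv+\frac12\int|E|^2dx+q\phi(t,\xi)+\frac{m_c}2|\dot\xi|^2,\qquad \eta(a,v)=\int_{\mu(v)}^a\big(e-M^{-1}(a')\big)\,da'.
\end{equation}
The function $\eta$ is nonnegative and convex in $a$. For the Maxwellian, $\eta=a\log(a/\mu)-a+\mu$.

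\begin{definition}\label{DefSol}
A \emph{finite energy solution} is a pair $(f,\xi)$, defined for $t\ge0$, with the following properties for some constants $A\ge M(0)$ and $\cF_0\ge0$.
\begin{enumerate}[label=(\alph*)]
\item We have $0\le f\le A$. For almost every $t$, $\phi(t)\in\dot H^1\subset L^6$, $\eta(f,v)\in L^1_{x,v}$ and $\cF(t)\le\cF_0$.
\item The curve $\xi$ is locally Lipschitz. The Vlasov equation, the Poisson equation and the conservation of charge $\partial_tn+\dv j=0$, where $j=\int v(f-\mu)\,dv$, hold in distributions.
\item We have $\sup_t\int_t^{t+1}\int|n|\,|x-\xi|^{-2}dxdt'<\infty$, and $m_c\ddot\xi=qE(t,\xi)$.
\end{enumerate}
\end{definition}

Lemma \ref{LemField} shows that all the terms make sense.

\begin{proposition}\label{PropEx}
Let $q>0$ and $f_0\ge0$ with $f_0-\mu\in C^1_c(\R^6)$. For any $\xi(0),\dot\xi(0)$ there is a finite energy solution with these data, and $\cF(t)\le\cF(0)$. It can be taken axisymmetric if the data are.
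\end{proposition}

\subsubsection{Fast particles}
Along a trajectory, $\frac d{dt}(e+\Phi)=\partial_t\Phi$. A particle which passes the charge with speed $\lambda\gg1$ therefore changes its energy by about $\lambda^{-1}$ times the integral of $\partial_t\Phi$ over a line. Since $f$ is constant on the trajectory, $f$ cannot agree with $M(e)$ both before and after the passage. So the particle contributes to $\iint\eta$. If $\Phi$ kept changing, these contributions would accumulate and exceed the free energy.

The difficulty is that the distant field might restore the energy of the particles. For the Maxwellian each of them contributes about $\exp(-c\lambda^2)$, so this must be excluded for times $\exp(C\lambda^2)$, with no decay of the field available. The field can only do much work on a beam of particles if it first concentrates the beam. Liouville's theorem limits the concentration in terms of the deflection which the field has already produced. This gives a closed inequality for the mean impulse (Lemmas \ref{LemAxi} and \ref{LemGen}).

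\subsubsection{The full result}
For a bounded function $Q\ge0$ on $[0,\infty)$ we set
\[
\langle Q\rangle=\limsup_{T\to\infty}\ \sup_{t\ge0}\ \frac1T\int_t^{t+T}Q(t')\,dt'.
\]
We fix an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

\begin{theorem}\label{ThmFull}
Let $\mu$ satisfy \eqref{HypM}, let $q\ne0$, and let $(f,\xi)$ be a finite energy solution. Assume one of the following:
\begin{enumerate}
\item[\rm(A)] the solution is axisymmetric;
\item[\rm(T)] there is $m<5$ such that $|M'(e)|\gtrsim(1+e)^{-1-m/2}$ for $e\ge0$.
\end{enumerate}
Then for all $h>0$ and $R\ge1$:
\begin{enumerate}[label=\rm(\roman*)]
\item The charge stops: $\langle|\dot\xi|\rangle=0$.
\item The field becomes static: $\big\langle\|\cE(t+h)-\cE(t)\|_{L^1(B_R(\xi(t)))}\big\rangle=0$.
\item The charge is screened: with $C$ independent of $R$,
\[
\Big\langle\Big|\,q+\int\chi\big(|x-\xi(t)|/R\big)\,n(t,x)\,dx\Big|\Big\rangle\le CR^{-1/2}.
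\]
\item There is $\varepsilon=\varepsilon(M,A)>0$ such that if $0<q\le\varepsilon$ and $\cF_0\le\varepsilon^2$, then
\[
\big\langle\|\cE(t,\xi(t)+\cdot)+\nabla\Phi_D\|_{L^1(B_R)}\big\rangle=0.
\]
Here the Debye potential $\Phi_D$ is the solution, vanishing at infinity, of the Poisson-Boltzmann equation
\begin{equation}\label{PB}
-\Delta\Phi_D=q\delta_0+\int M(e+\Phi_D)\,dv-1.
\end{equation}
\end{enumerate}
\end{theorem}

Condition (T) holds for the Poisson equilibrium, with $m=4$.

\begin{remark}\label{RemSign}
Property (c) enters this theorem only to pass from $\langle|\xi(t+h)-\xi(t)|\rangle=0$ to (i). This weaker form of (i), as well as (ii) and (iii), holds for either sign of $q$ and any notion of solution which implies (a) and (b).
\end{remark}

\subsection{Organization of the paper}
Section \ref{SecFast} studies fast trajectories in a field of finite energy. Section \ref{SecNL} treats the nonlinear problem. We construct solutions in Section \ref{SecEx}, prove Theorem \ref{ThmFull} in Section \ref{SecAs}, and obtain the rate \eqref{Rate} in Section \ref{SecRate}.

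\section{Fast trajectories}\label{SecFast}

In this section $(f,\xi)$ satisfies (a) and (b). Implicit constants may depend on $M,A,q,m_c,\cF_0$. We write $r=|x-\xi(t)|$.

\subsection{Electric field and characteristics}

\begin{lemma}\label{LemField}
Let $\sigma=\int\eta(f,v)\,dv$. With constants depending only on $M$ and $A$,
\begin{equation}\label{Mom}
\int|f-\mu|\,dv\lesssim\sigma^{1/2}+\sigma^{3/5},\qquad\int|v||f-\mu|\,dv\lesssim\sigma^{1/2}+\sigma^{4/5},
\end{equation}
\begin{equation}\label{Coer}
\|\phi\|_{L^\infty}\lesssim\|E\|_{L^2}+\|\sigma\|_{L^1}^{1/2}+\|\sigma\|_{L^1}^{3/5},\qquad \|\sigma\|_{L^1}+\|E\|_{L^2}^2+m_c|\dot\xi|^2\lesssim\cF_0+q^2+|q|^{5/2}.
\end{equation}
Moreover, uniformly in time,
\begin{equation}\label{Ebd}
\|E\|_{L^{15/4}}+\|\nabla E\|_{L^2+L^{5/3}}+\|\partial_tE\|_{L^2+L^{5/4}}+\|\partial_t\phi\|_{L^6+L^{15/7}}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
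For $\theta>0$, the definition of $\eta$ gives
\begin{equation}\label{Fen0}
\eta(a,v)\ge\theta\big(a-M(e-\theta)\big)_++\theta\big(M(e+\theta)-a\big)_+.
\end{equation}
Let $\nu$ be the measure $|M'(e')|\,de'$ restricted to $\{M(e')\le A\}$. It is finite, and $\int|e'|^{3/2}d\nu<\infty$ because $\mu\in L^1$. For $0\le a\le A$, \eqref{Fen0} implies
\begin{equation}\label{Fen}
|a-\mu(v)|\le\eta(a,v)/\theta+\nu([e-\theta,e+\theta]).
\end{equation}
The set $\{v:|e-e'|\le\theta\}$ has volume $O(\theta|e'|^{1/2}+\theta^{3/2})$. Hence $\int|f-\mu|\,dv\lesssim\sigma/\theta+\theta+\theta^{3/2}$. Next replace $\theta$ by $\theta|v|$ in \eqref{Fen}. The integral of $|v|$ over $\{|e-e'|\le\theta|v|\}$ is $O(\theta|e'|^{3/2}+\theta^4)$, so $\int|v||f-\mu|\,dv\lesssim\sigma/\theta+\theta+\theta^4$. Optimizing in $\theta$ gives \eqref{Mom}.

Thus $n\in L^2+L^{5/3}$ and $j\in L^2+L^{5/4}$. As $5/3>3/2$, interior elliptic estimates give $\|\phi\|_{L^\infty}\lesssim\|\phi\|_{L^6}+\|n\|_{L^2+L^{5/3}}$. This is the first bound in \eqref{Coer}. The second follows from $\cF\le\cF_0$ and Young's inequality. Finally, \eqref{Ebd} follows from $-\Delta\phi=n$, $\Delta\partial_t\phi=\dv j$ and $E\in L^2$, by the Calder\'on-Zygmund and Sobolev inequalities.
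\end{proof}

Let $\lambda$ be large. We remove the singularity at a negligible scale by setting
\[
G_\lambda(x)=\big(1-\chi(2\lambda^3|x|)\big)G(x),\qquad\Phi_\lambda=\phi+qG_\lambda(x-\xi(t)).
\]
The Hamiltonian vector field of $e+\chi(|v|/4\lambda)\Phi_\lambda$ is divergence free and belongs to $L^\infty_tW^{1,1}_{loc}$. Divided by $1+|v|$, it belongs to $L^\infty_t(L^1+L^\infty)$. By DiPerna and Lions \cite{DL}, such a field has a flow, defined and invertible almost everywhere, which preserves Lebesgue measure. Its integral curves $(X,V)$ will be called \emph{trajectories}. In the open set
\[
\mathcal O=\{(t,x,v):|v|<4\lambda,\ r>\lambda^{-3}\}
\]
the vector field equals $(v,\cE)$.

By the commutator lemma of \cite{DL}, mollifications of $f$ solve the Vlasov equation up to an error which tends to zero in $L^1_{loc}(\mathcal O)$. We may compose with the flow, since it preserves measure. Therefore, for almost every trajectory and on every time interval that it spends in $\mathcal O$,
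\begin{equation}\label{Transport}
f(t,X,V)\ \text{ is a.e.\ constant},\qquad\frac d{dt}\Big(\frac{|V|^2}2+\Phi(t,X)\Big)=\partial_t\Phi(t,X).
\end{equation}
The second identity is obtained in the same way, by mollifying $\Phi_\lambda\in W^{1,1}_{loc}$. In the axisymmetric case $(X\wedge V)_3$ is constant as well.

\subsection{A beam of fast particles}
We choose parameters $b,s_1,\delta,S$ and a time interval $I$ of length $T$ such that
\begin{equation}\label{Param}
b\ge\lambda^{-3/2},\quad r_1:=\lambda s_1\ge\max\{1,10b\},\quad0<\delta\le1,\quad T\ge S\ge4s_1,\quad I\subset[S,\infty).
\end{equation}
Unless we say otherwise, the estimates are uniform in these parameters. Let
\[
\mathcal V=\{w\in\R^3:1\le|w|\le2,\ |w_3|\le|w|/2\}.
\]
We pick $(t_0,y,v)$ uniformly in $I\times B_b\times\lambda\mathcal V$, and write $\PP$ and $\EE$ for the corresponding probability and mean. Let $(X(s),V(s))$ be the state at time $t_0+s$ of the trajectory which is at $(\xi(t_0)+y,v)$ at time $t_0$. We call $s$ the \emph{age}. Fields and $r$ are evaluated at $(t_0+s,X(s))$ when no argument is shown. We also set $\overline X(s)=\xi(t_0)+y+sv$. For $s\ge0$ define
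\[
J(s)=\int_0^s|\cE|\,ds',\qquad P(s)=\int_0^ss'|\cE|\,ds'.
\]
Let $\tau$ be the first age in $[0,S]$ at which one of the events
\begin{equation}\label{Stop}
J(\min\{s,2s_1\})=\frac\lambda{20},\qquad P(\min\{s,2s_1\})=b,\qquad\int_{s_1}^s|\cE|\,ds'=\delta,\qquad r\le\lambda^{-3}
\end{equation}
occurs, and let $\tau=S$ if none does. Put
\[
\tau_1=\min\{\tau,2s_1\},\qquad\Jn=J(\tau_1),\qquad\Jf=\one_{\{\tau>s_1\}}\int_{s_1}^\tau|\cE|\,ds.
\]
For $0\le s<\tau$ the trajectory stays in $\mathcal O$. Since $\xi$ is Lipschitz and $\frac d{ds}(X-sV)=-s\cE$,
\begin{equation}\label{Kin}
|V-v|\le\frac\lambda{10},\qquad\frac{\lambda s}2-b\le r\le3\lambda s+b,\qquad d(s):=\Big|V-\frac{X-\xi(t_0)}s\Big|\le\frac{b+P(s)}s.
\end{equation}
Suppose the trajectory is at $(t,x)$ with $r\ge2b$. Then $V$ lies within $d(s)$ of the curve
\begin{equation}\label{Curve}
\Gamma_{t,x}=\Big\{\frac{x-\xi(t-s)}s:\ \frac r{6\lambda}\le s\le\min\Big\{\frac{3r}\lambda,t\Big\}\Big\}.
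\end{equation}
This curve has speed $O(\lambda^2/r)$ in the parameter $s$, and so has length $O(\lambda)$.

Take any measurable set of quadruples $(t_0,y,v,s)$ with $0\le s<\tau$. Its \emph{occupation measure} is the image of $\PP\otimes ds$ on this set under the map to $(t_0+s,X(s),V(s))$. It lives on a time interval of length at most $2T$.

\begin{lemma}\label{LemLiou}
Every occupation measure has a density $\mathfrak f(t,x,v)\le\Theta:=C/(Tb^2\lambda^4)$.
\end{lemma}

\begin{proof}
Fix a trajectory and a time $t$. Consider the times $t_0\le t$ at which it lies in $B_b(\xi(t_0))\times\lambda\mathcal V$, and for which it is not stopped before time $t$. By \eqref{Kin}, any two of these times differ by at most $4b/\lambda$. As the flow preserves measure, Fubini's theorem gives $\mathfrak f\le(4b/\lambda)/|I\times B_b\times\lambda\mathcal V|$.
\end{proof}

\subsubsection{The near field}

\begin{lemma}\label{LemNear}
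For every measurable $g\ge0$,
\begin{equation}\label{Near}
\EE\int_0^{\tau_1}g(t_0+s,X(s))\,ds+\EE\int_0^{2s_1}g(t_0+s,\overline X(s))\,ds\lesssim\frac1\lambda\,\operatorname*{ess\,sup}_t\int_{r\le7r_1}\frac{g(t,x)}{(b+r)^2}\,dx.
\end{equation}
In addition,
\begin{equation}\label{Near2}
\EE\int_0^{\tau_1}|E|\,ds\lesssim\frac1\lambda,\qquad\EE\Jn\lesssim\frac{1+b^{-1}}\lambda,\qquad\PP(\tau<S)\lesssim\frac1{\lambda^2}+\frac{r_1^{1/2}+\log\lambda}{b\lambda^2}+\frac{\EE\Jf}\delta.
\end{equation}
\end{lemma}

\begin{proof}
For $s<\tau_1$ and $r\ge2b$ we have $d(s)\le2b/s\lesssim\lambda b/r$. By \eqref{Curve}, the velocities present at $(t,x)$ fill a volume $O(\lambda^3b^2/(b+r)^2)$. This bound is trivial for $r\le2b$. By Lemma \ref{LemLiou}, $\int\mathfrak f\,dv\lesssim(T\lambda)^{-1}(b+r)^{-2}$, which gives \eqref{Near} for $X$. The same proof applies to the free flow, hence to $\overline X$.

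Since $E\in L^2\cap L^{15/4}$, we have $\int|E|r^{-2}dx\lesssim1$. Also $\int r^{-2}(b+r)^{-2}dx\lesssim1/b$. This gives the first two bounds in \eqref{Near2}. As $s\lesssim(b+r)/\lambda$,
\[
\EE P(\tau_1)\lesssim\lambda^{-2}\sup_t\int_{r\le7r_1}\frac{|\cE|}{b+r}\,dx\lesssim\lambda^{-2}(r_1^{1/2}+\log\lambda).
\]
Markov's inequality now handles the first three events in \eqref{Stop}. For the fourth, note that $\PP(|y|\le2\lambda^{-3})\lesssim\lambda^{-3}$. Any other trajectory which reaches $r=\lambda^{-3}$ first spends a time $\gtrsim\lambda^{-4}$ in $\{r\le2\lambda^{-3}\}$, at ages below $\tau_1$. By \eqref{Near} this has probability $O(\lambda^{-6}b^{-2})=O(\lambda^{-3})$.
\end{proof}

\subsubsection{The far field in the axisymmetric case}
At ages $s\ge s_1$ we have $r\approx\lambda s$ and $r\ge\max\{4b,2/5\}$, so $\cE$ is bounded in $L^2$ on the region visited. Let $\mathfrak f$ be the occupation density of some set of such ages, and $\varrho=\int\mathfrak f\,dv$. The mean impulse received on this set is
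\begin{equation}\label{CS}
\iint|\cE|\varrho\,dxdt\lesssim T^{1/2}\|\varrho\|_{L^2_{t,x}}.
\end{equation}
The point of the next estimate is that it does not depend on $S$.

\begin{lemma}\label{LemAxi}
If the solution is axisymmetric, then $\EE\Jf\lesssim\lambda^{-1}r_1^{-1/2}+b^{-1}\lambda^{-3}$.
\end{lemma}

\begin{proof}
We use all ages $s_1\le s<\tau$. By \eqref{Kin} and the definition of $\mathcal V$, the distance from $X$ to the axis is at least $\lambda s/2$. Moreover $|(X\wedge V)_3|=|(y\wedge v)_3|\le2\lambda b$. So the component of $V$ normal to the plane spanned by $X$ and $e_3$ is $O(\lambda b/r)$. The curve $\Gamma_{t,x}$ lies in this plane. Hence for any $D>0$, the velocities present at $(t,x)$ and within distance $D$ of $\Gamma_{t,x}$ fill a volume $O(\lambda D\cdot\lambda b/r)$. It follows that
\[
\varrho\lesssim\Theta\,\frac{\lambda^2b}r\,D+\frac1D\int\operatorname{dist}(v,\Gamma_{t,x})\,\mathfrak f\,dv.
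\]
We optimize in $D$, square, and integrate in $(t,x)$. This yields
\[
\iint\varrho^2dxdt\lesssim\Theta\lambda b\ \EE\int_{s_1\le s<\tau}\frac{d(s)}s\,ds.
\]
By \eqref{Kin}, $d(s)\le s^{-1}\big(2b+\int_{s_1}^ss'|\cE|\,ds'\big)$. By Fubini's theorem the last integral is therefore at most $2b/s_1+\Jf$. Together with \eqref{CS}, we get
\[
(\EE\Jf)^2\lesssim\frac1{b\lambda^3}\Big(\frac b{s_1}+\EE\Jf\Big).
\]
Since $\EE\Jf\le\delta$ is finite, the claim follows.
\end{proof}

\subsubsection{The far field without symmetry}
We use the following theorem of Serre \cite{Se1,Se2}. If $\mathsf A\in L^1(\R^N)$ takes values in the nonnegative symmetric $N\times N$ matrices, $N\ge2$, and its row-wise divergence is a finite measure, then
\begin{equation}\label{Serre}
\int_{\R^N}(\det\mathsf A)^{\frac1{N-1}}\le C_N\|\dv\mathsf A\|_{\mathcal M}^{\frac N{N-1}}.
\end{equation}
We also need an elementary bound. If $0\le g\le\Theta$ on $\R^3$ and $\int g=\varrho$, then for any $\bar v$,
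\begin{equation}\label{Det}
\det\int(v-\bar v)\otimes(v-\bar v)\,g\,dv\gtrsim\varrho^5\Theta^{-2}.
\end{equation}
Indeed, a volume preserving linear map makes this matrix scalar, and its trace is then smallest when $g$ equals $\Theta$ on a ball.

\begin{lemma}\label{LemGen}
If $b\ge1$ and $s_1=1/\delta$, then $\EE\Jf\le C_b\,\lambda^{-3/2}S^{1/6}\delta^{2/3}$.
\end{lemma}

\begin{proof}
Here constants depend on $b$. Fix $\Sigma=2^ks_1\le S$, $k\ge0$, and consider the ages in $[\Sigma,2\Sigma]\cap[0,\tau)$. Partition time into intervals of length $\delta\Sigma/\lambda$, and velocity space into cubes of side $\delta$. Sort the trajectories with $\tau>s_1$ into groups $\alpha$, according to the interval containing $t_0$ and the cube containing $V(s_1)$. Let $p_\alpha$ be the probability of a group, $\mathfrak f_\alpha$ its occupation density, and $\varrho_\alpha=\int\mathfrak f_\alpha dv$.

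For fixed $t_0$, the state of a group at age $s_1$ lies in a set of volume $O(\delta^3)$, because $|X-\xi(t_0)-s_1V|\le2b$. As the flow preserves measure,
\[
p_\alpha\lesssim\frac{\delta\Sigma}{\lambda T}\cdot\frac{\delta^3}{\lambda^3}.
\]

At most $O(\lambda/\delta)$ groups are present at a given point $(t,x)$. Indeed, only $O(\lambda/\delta)$ time intervals are relevant. On each of them $(x-\xi(t_0))/(t-t_0)$ varies by $O(\delta)$, and by \eqref{Kin} this vector is within $O(\delta)$ of $V(s_1)$.

Let $v_\alpha$ be the center of the cube of a group. In the variables $t'=\delta t$, $x'=x-tv_\alpha$, each trajectory of the group is a curve with tangent $(1,w)$, where $w=(V-v_\alpha)/\delta$ is bounded by $2$ and has total variation at most $1$. Let $\mathsf A=\int(1,w)\otimes(1,w)\,\mathfrak f_\alpha dv$. Testing $\mathsf A$ against a gradient and integrating by parts along each curve, we find $\|\dv_{t',x'}\mathsf A\|_{\mathcal M}\lesssim p_\alpha$. By \eqref{Det} with $\bar v$ the mean velocity, $\det\mathsf A\gtrsim\delta^{-6}\Theta^{-2}\varrho_\alpha^6$. So \eqref{Serre} with $N=4$ gives $\iint\varrho_\alpha^2dxdt\lesssim\delta\,\Theta^{2/3}p_\alpha^{4/3}$. Since $\sum p_\alpha\le1$,
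\[
\iint\Big(\sum_\alpha\varrho_\alpha\Big)^2dxdt\lesssim\lambda\,\Theta^{2/3}\max_\alpha p_\alpha^{1/3}\lesssim T^{-1}\lambda^{-3}\Sigma^{1/3}\delta^{4/3}.
\]
We insert this in \eqref{CS} and sum over $\Sigma$.
\end{proof}

\subsection{The field does no net work}
Everything above holds for negative ages as well, with a stopping age defined in the same way. From now on $\Jn$ and $\Jf$ denote the sums of the forward and backward quantities. We let $\cG$ be the event that both stopping ages equal $S$.

On $\cG$, \eqref{Transport} shows that $f$ has a constant value $M(e_*)$ along the trajectory for $|s|<S$, where $e_*\in(-\infty,\infty]$. We set
\[
\Delta=\sup_{s_1\le|s|\le S}\Big|\frac{|V(s)|^2}2-e_*\Big|,\qquad\kappa_\lambda=\min_{0\le e\le5\lambda^2}|M'(e)|.
\]

\begin{lemma}\label{LemWork}
For every $\theta>0$,
\[
\EE\big[\one_\cG\min\{1,\theta\Delta\}\big]\lesssim\theta\lambda\,\EE\Jf+(1+\theta)(S\kappa_\lambda b^2\lambda^4)^{-1/2}.
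\]
\end{lemma}

\begin{proof}
For $e=|V(s)|^2/2$ we have
\[
\eta(M(e_*),V)=\int_e^{e_*}(e'-e)|M'(e')|\,de'\ge\tfrac12\kappa_\lambda\min\{1,|e-e_*|\}^2.
\]
Let $\omega_\pm$ be the infimum of $\min\{1,|e-e_*|\}$ over $s_1\le\pm s\le S$. By Lemma \ref{LemLiou} and \eqref{Coer},
\[
S\kappa_\lambda\,\EE[\one_\cG\,\omega_\pm^2]\lesssim\EE\Big[\one_\cG\int_{s_1\le\pm s\le S}\eta\,ds\Big]\lesssim\Theta T\lesssim b^{-2}\lambda^{-4}.
\]
On each of the two ranges of ages, $e$ oscillates by at most $3\lambda\Jf$. Hence
$\min\{1,\theta\Delta\}\le(1+\theta)(\omega_++\omega_-)+3\theta\lambda\Jf$, and the lemma follows.
\end{proof}

\section{Nonlinear analysis}\label{SecNL}

\subsection{Global existence}\label{SecEx}

\begin{proof}[Proof of Proposition \ref{PropEx}]
{\bf Regularization.} Let $\varphi_k$ be a radially nonincreasing mollifier at scale $1/k$, and let $U_k=\varphi_k*(\exp(-|x|/k)G)$. This is a radially nonincreasing Schwartz function. By Gauss's law, $|\nabla U_k|\le|\nabla G|$ and $U_k\le G$. We solve \eqref{VP} with
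\[
\phi_k=U_k*n_k,\qquad E_k=-\nabla\phi_k,\qquad\cE_k=\varphi_k*E_k-q\nabla U_k(x-\xi_k).
\]
The field $\cE_k$ and its derivatives are bounded in $L^1\cap L^\infty$ by $C_k(1+\|f_k-\mu\|_{L^1})$. Also $\frac d{dt}\|f_k-\mu\|_{L^1}\le\|\cE_k\|_{L^1}\|\nabla\mu\|_{L^1}$. Such fields propagate the bound $|\nabla_{x,v}f|\lesssim(1+|v|)^{-4}$ on bounded time intervals. So two solutions driven by different fields satisfy $\frac d{dt}\|f-f'\|_{L^1}\lesssim\|\cE-\cE'\|_{L^1}$. Picard iteration therefore gives a unique global solution $(f_k,\xi_k)$, which inherits the symmetries of the data.

Since $|v||\nabla\mu|\in L^1$, we have $|v|(f_k-\mu)\in L^1$. Along characteristics, $\frac d{dt}\eta=(f_k-\mu)v\cdot\cE_k$. Together with $\partial_tn_k+\dv j_k=0$, this shows that \eqref{Free} is conserved once $\frac1{2k^2}\int\phi_k^2$ is added to it. Finally, $-\Delta\phi_k=(\varphi_k-k^{-2}U_k)*n_k$, and this kernel has $L^1$ norm at most $2$. So Lemma \ref{LemField} holds uniformly in $k$.

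{\bf Compactness.} Along a subsequence, $\xi_k\to\xi$ locally uniformly and $f_k(t)\rightharpoonup f(t)$ weakly-$*$ for each $t$. By \eqref{Ebd}, we may also assume that $E_k\to E$ in $C_tL^2_{loc}$ and that $\phi_k\to\phi$ locally uniformly. Inequality \eqref{Fen}, with $\theta|v|$ in place of $\theta$, gives
\[
\int_{|v|\ge R}|v||f_k-\mu|\,dv\le\sigma_k/\theta+o(1)\qquad\text{as }R\to\infty,
\]
for each $\theta$. Hence $n_k\rightharpoonup n$ and $j_k\rightharpoonup j$, and (b) follows.

{\bf The force on the charge.} Let $z=x-\xi_k(t)$. The force is $q\int\nabla U_k(z)n_k\,dx$. Its part away from $z=0$ converges, since there $\nabla U_k\to\nabla G$ in $L^2\cap L^{5/2}$. We claim that
\begin{equation}\label{Equi}
\sup_{k,t}\int_t^{t+1}\!\!\int_{|z|\le1}|\nabla U_k||n_k|<\infty,\qquad\lim_{\epsilon\to0}\limsup_{k\to\infty}\int_t^{t+1}\!\!\int_{|z|\le\epsilon}|\nabla U_k||n_k|=0.
\end{equation}
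This implies that $\dot\xi_k\to\dot\xi$ locally uniformly and that (c) holds. Then (a) follows by lower semicontinuity.

To prove \eqref{Equi}, let $F=(f_k-\mu(v/2))_+$. Then $|n_k|\le9+\int F\,dv$. By \eqref{Fen0} with $\theta=3|v|^2/8$, we have $\iint|v|^2F\lesssim1$. So $\int F\,dv$ is bounded in $L^{5/3}$. Write $D$ for the derivative along characteristics. Then $|DF|\le|\cE_k||(\nabla\mu)(v/2)|$.

Let $H=e+qU_k(z)$, so that $DH=v\cdot(\varphi_k*E_k)-q\dot\xi_k\cdot\nabla U_k$. For $R,\Lambda\ge1$ let $\zeta=1-\chi(H/\Lambda)$ and $\chi_R=\chi(|z|/R)$. If $\perp$ denotes the part orthogonal to $z$, then $v_\perp\cdot(v-\dot\xi_k)_\perp\ge-|\dot\xi_k|^2/4$. Therefore, on $|z|\le2R$,
\[
D\Big(\zeta\chi_R\,\frac{v\cdot z}{|z|}\Big)\ge q\chi_R|\nabla U_k|\big(\zeta-C\Lambda^{-1/2}\big)-C\one_{\{H\ge\Lambda\}}\Big(\frac1{|z|}+|\varphi_k*E_k|\Big)-\frac{C|v|^2}R.
\]
The same inequality holds with $\zeta\equiv1$, without the indicator and the term $C\Lambda^{-1/2}$. We multiply by $F$ and integrate over phase space and over $[t,t+1]$. With $\zeta\equiv1$ and $R=1$, all the other terms are bounded, because $|z|^{-1}+|\varphi_k*E_k|$ is bounded in $L^{11/4}_{loc}$. This gives the first part of \eqref{Equi}.

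Next, $\{H\ge\Lambda\}\subset\{|v|^2\ge\Lambda\}\cup\{|z|\le q/\Lambda\}$. So as $\Lambda\to\infty$, $\int\one_{\{H\ge\Lambda\}}F\,dv\to0$ in $L^p$ for $1\le p<5/3$, uniformly in $k$. For fixed $R$, the boundary terms, the term with $DF$ and the term with the indicator then tend to zero. We obtain
\[
\int_t^{t+1}\!\!\iint\zeta\chi_R|\nabla U_k|F\le C/R+o(1)\qquad\text{as }\Lambda\to\infty.
\]
Since $\zeta=1$ on $|z|\le q/(16\pi\Lambda)$ for large $k$, the second part of \eqref{Equi} follows.
\end{proof}

\subsection{Asymptotic behavior}\label{SecAs}

\subsubsection{The X-ray transform of $\partial_t\Phi$}
Fix $\gamma\in(0,1/4)$, with $m<5-3\gamma$ in case (T). We take
\[
\delta=\lambda^{-2-\gamma},\qquad s_1=1/\delta,\qquad r_1=\lambda^{3+\gamma},\qquad S=\begin{cases}\lambda^5+1/\kappa_\lambda&\text{in case (A)},\\ \lambda^{5-3\gamma}&\text{in case (T)}.\end{cases}
\]
Let $u_\lambda=\partial_t\Phi_\lambda$. For $b\ge1$ and $t_0\ge S$, define
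\[
L_\lambda(t_0,y,v)=\lambda\int\chi(s/s_1)\,u_\lambda(t_0+s,\overline X(s))\,ds,
\]
and let $\mathcal D_{\lambda,b}(t_0)$ be the average of $\min\{1,|L_\lambda|\}$ over $(y,v)\in B_b\times\lambda\mathcal V$. For $t_0<S$ we set $\mathcal D_{\lambda,b}(t_0)=1$.

\begin{proposition}\label{PropX}
Under {\rm(A)} or {\rm(T)}, we have $\lim_{\lambda\to\infty}\langle\mathcal D_{\lambda,b}\rangle=0$ for each $b\ge1$.
\end{proposition}

\begin{proof}
We must show that $L_\lambda\to0$ in probability, uniformly in the interval $I$ of \eqref{Param}. By Lemmas \ref{LemAxi} and \ref{LemGen}, $\EE\Jf/\delta$ is $O(\lambda^{-(1-\gamma)/2})$ in case (A) and $O(\lambda^{-\gamma/6})$ in case (T). So \eqref{Near2} gives $\PP(\cG)\to1$. In both cases $S\kappa_\lambda\lambda^2\to\infty$. Lemma \ref{LemWork} with $\theta=\lambda$ then shows that $\lambda\Delta\to0$ in probability.

On $\cG$, we use \eqref{Transport} and integrate by parts to get
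\[
\Big|\int\chi(s/s_1)\,u_\lambda(t_0+s,X(s))\,ds\Big|\lesssim\Delta+\frac1{s_1}\int_{s_1\le|s|\le2s_1}|\Phi|\,ds.
\]
In the last integral $r\approx r_1$, and $\Phi$ is bounded in $L^6(\{r\ge1\})$. By \eqref{Near}, the mean of the last term is $O(r_1^{-1/2})=o(1/\lambda)$.

It remains to replace $X$ by $\overline X$. We have $|X-\overline X|\le|s|\Jn$ for $|s|\le2s_1$. For $x,x'$ outside a null set,
\begin{equation}\label{MaxF}
|u_\lambda(t,x)-u_\lambda(t,x')|\lesssim|x-x'|\big(N(t,x)+N(t,x')\big),\qquad N=\mathsf M|\partial_tE|+(\lambda^{-3}+r)^{-3},
\end{equation}
where $\mathsf M$ is the Hardy-Littlewood maximal operator in $x$. By \eqref{Ebd}, $\mathsf M|\partial_tE|$ is bounded in $L^2+L^{5/4}$. The resulting error in $L_\lambda$ is at most a constant times
\[
(\lambda\Jn)\cdot\int_{|s|\le2s_1}|s|\big(N(t_0+s,X)+N(t_0+s,\overline X)\big)\,ds.
\]
The first factor has bounded mean by \eqref{Near2}. By \eqref{Near}, the mean of the second one on $\cG$ is
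\[
\lesssim\lambda^{-2}\operatorname*{ess\,sup}_t\int_{r\le7r_1}\frac N{b+r}\,dx\lesssim\lambda^{-2}\big(r_1^{1/2}+\log\lambda\big)\to0.
\]
So the product tends to zero in probability.
\end{proof}

\subsubsection{Static limits}
Call a sequence of times $t_k$ \emph{quiet} if there are $\lambda_k\to\infty$ such that $\int_{t_k-b}^{t_k+b}\mathcal D_{\lambda_k,b}\,dt\to0$ for every integer $b\ge1$. Such a sequence tends to infinity.

\begin{lemma}\label{LemStatic}
Let $t_k$ be quiet, and set $\xi_k(t)=\xi(t_k+t)-\xi(t_k)$ and $\cE_k(t,x)=\cE(t_k+t,\xi(t_k)+x)$. Along a subsequence and locally uniformly in $t\in\R$, we have $\xi_k(t)\to0$ and $\cE_k(t)\to\cE_*$ in $L^1_{loc}$, where $\cE_*$ does not depend on time.
\end{lemma}

\begin{proof}
By Lemma \ref{LemField} and the theorems of Rellich and Arzel\`a-Ascoli, a subsequence converges in this sense to some $\xi_*(t)$ and $\cE_*(t)$. Let $u_k$ be the translate of $u_{\lambda_k}$ by $(t_k,\xi(t_k))$. After the substitution $v=\lambda_kw$, $s=\ell/\lambda_k$, quietness says that
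\[
\mathcal X_ku_k(t,x,w):=\int\chi(\ell/\lambda_k^{3+\gamma})\,u_k(t+\ell/\lambda_k,x+\ell w)\,d\ell
\]
tends to zero in measure on bounded subsets of $\R\times\R^3\times\mathcal V$.

Fix $a\in\R^3$ and let $g_k=u_k(t,x+a)-u_k(t,x)$. By \eqref{Ebd}, and because $\nabla G_\lambda(\cdot+a)-\nabla G_\lambda$ is bounded in $L^{5/4}$, the sequence $g_k$ is bounded in $L^\infty_t(L^2+L^{5/4})$. It converges in distributions to
\[
g=-\partial_t\int_0^1a\cdot\cE_*(t,x+\theta a)\,d\theta.
\]
We split the integral $\mathcal X_kg_k$ at $|\ell|=\ell_0\ge1$. For fixed $t,x$ and $|\ell|\ge1$, scaling gives
\[
\|g_k(t+\ell/\lambda_k,x+\ell w)\|_{L^{5/4}(\mathcal V,dw)}\lesssim|\ell|^{-3/2}.
\]
So the part $|\ell|\ge\ell_0$ is $O(\ell_0^{-1/2})$ in $L^{5/4}_{loc}$, uniformly in $k$. The part $|\ell|\le\ell_0$ is bounded in $L^{5/4}_{loc}$ and converges weakly to $\int_{-\ell_0}^{\ell_0}g(t,x+\ell w)\,d\ell$. Thus $\mathcal X_kg_k$ is bounded in $L^{5/4}_{loc}$ and converges weakly to $\int_\R g(t,x+\ell w)\,d\ell$. It also tends to zero in measure, so this limit vanishes.

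Integrating over $w\in\mathcal V$, we find $K*g(t)=0$ for almost every $t$, where $K(x)=|x|^{-2}\one_{\{|x_3|\le|x|/2\}}\in L^1+L^2$. The Fourier transform of $K$ at a frequency $\omega$ is $\pi/|\omega|$ times the length of $\{w\in\mathbb S^2:w\perp\omega,\ |w_3|\le1/2\}$. This is positive, so $g=0$. As $a$ is arbitrary, $\partial_t\cE_*=0$.

Finally, $\dv\cE_*$ is the sum of a locally integrable function and of $q\delta_{\xi_*(t)}$. Since $q\ne0$, the point $\xi_*(t)$ does not depend on $t$, and it equals $\xi_*(0)=0$.
\end{proof}

We record some properties of such a limit. We have $\cE_*=-\nabla\Phi_*$ with $\Phi_*=qG+\phi_*$. Take a weak-$*$ limit of the translates of $f$, and then a weak-$*$ limit of its averages over long time intervals. This produces $0\le f_*(x,v)\le A$ with
\begin{equation}\label{Stat}
v\cdot\nabla_xf_*+\cE_*\cdot\nabla_vf_*=0,\qquad-\Delta\phi_*=\int(f_*-\mu)\,dv.
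\end{equation}
Here \eqref{Mom} controls the large velocities. By convexity, $f_*$ and $\phi_*$ obey the uniform bounds given by \eqref{Coer}. We test \eqref{Stat} with $\psi_0(v)=\chi(|v|)v$. Since $\int\nabla\psi_0\,\mu\,dv=c_1\mathrm{Id}$ with $c_1=-\frac13\int\chi\,v\cdot\nabla\mu\,dv>0$, we get
\begin{equation}\label{Hydro}
c_1\cE_*=\dv\Pi-B\cE_*,\qquad\Pi=\int\psi_0\otimes v\,(f_*-\mu)\,dv,\qquad B=\int\nabla\psi_0\,(f_*-\mu)\,dv.
\end{equation}
For $0\le a\le A$ we have $\partial_a^2\eta\gtrsim1$, hence $\eta(a,v)\gtrsim(a-\mu)^2$. So $\Pi$ and $B$ are bounded in $L^2\cap L^\infty$. As $\cE_*\in L^1+L^2$, it follows that for $\chi_R=\chi(|x|/R)$ and $R\ge1$,
\begin{equation}\label{Screen}
\Big|\int\nabla\chi_R\cdot\cE_*\,dx\Big|\lesssim\|\nabla^2\chi_R\|_{L^2}+\|\nabla\chi_R\|_{L^\infty}\lesssim R^{-1/2}.
\end{equation}

\subsubsection{The Debye cloud}
In general $f_*$ might contain trapped particles. We now exclude this at small energy.

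\begin{lemma}\label{LemDebye}
If $0<q\le\varepsilon$ and $\cF_0\le\varepsilon^2$, with $\varepsilon=\varepsilon(M,A)$ small, then $\Phi_*=\Phi_D$.
\end{lemma}

\begin{proof}
In this proof constants depend only on $M$ and $A$.

{\bf The Debye potential.} Let $\mathcal R(p)=\int M(e+p)\,dv$. By \eqref{HypM}, $\mathcal R'$ is negative, continuous and bounded on $[-1,\infty)$. Put $c_0=-\mathcal R'(0)$. If $-C\varepsilon\le\Psi_i\le C\varepsilon(1+G)$ for $i=1,2$, then
\[
\mathcal R(\Psi_1)-\mathcal R(\Psi_2)=-(c_0+W)(\Psi_1-\Psi_2),
\]
where $W$ is bounded, and $W=o(1)$ on $\{|x|\ge\varepsilon^{1/2}\}$ as $\varepsilon\to0$. Since $W^{2,p}\subset L^\infty$ for $p>3/2$,
\begin{equation}\label{Small}
\|W\psi\|_{L^p}\le o(1)\|\psi\|_{W^{2,p}},\qquad p\in\{5/3,2\}.
\end{equation}
The contraction principle then gives a radial solution of \eqref{PB} with $\Phi_D-q\exp(-\sqrt{c_0}|x|)G=O(q)$ in $H^2$. By the maximum principle it is the only solution vanishing at infinity, and $\Phi_D\ge0$. So $\Phi_D$ is subharmonic away from the origin. As it tends to zero, it is radially nonincreasing.

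Let $H=e+\Phi_*$, $u=f_*-M(H)$ and $\psi=\Phi_*-\Phi_D$. By \eqref{Coer}, the norms $\|\phi_*\|_{L^\infty}$, $\|f_*-\mu\|_{L^2}$, $\|\cE_*\|_{L^2+L^{6/5}}$ and $\|\nabla\psi\|_{L^2}$ are $O(\varepsilon)$. By \eqref{Hydro}, $\|\Phi_*\|_{L^2}\lesssim\|\Pi\|_{L^2}+\|B\cE_*\|_{L^{6/5}}\lesssim\varepsilon$. Consequently $\|u\|_{L^2}\lesssim\varepsilon$ and $\psi\in L^2$. Subtracting \eqref{PB} from \eqref{Stat} gives
\begin{equation}\label{Ell}
(-\Delta+c_0+W)\psi=\int u\,dv=:n_u.
\end{equation}

{\bf Trapped particles.} For $\ell,\Lambda>0$ let $F$ be the indicator of $\{|u|>\ell,\ H<\Lambda\}$, and $\varrho=\int F\,dv$. On the support of $F$, $|v|$ is bounded and $x$ stays away from $0$. Moreover $\|\varrho\|_{L^1}\lesssim\varepsilon^2/\ell^2$. By renormalization \cite{DL}, $F$ solves the Vlasov equation in \eqref{Stat}. Hence $\mathsf A=\int v\otimes v\,F\,dv$ satisfies $\dv\mathsf A=\varrho\,\cE_*$.

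Testing with $x/|x|$, whose gradient is nonnegative, gives $\int\varrho\,\cE_*\cdot x/|x|\le0$. As $\Phi_D$ is radially nonincreasing, this implies $\int\varrho|\nabla\Phi_D|\le\int\varrho|\nabla\psi|$. Now \eqref{Serre} with $N=3$ and \eqref{Det} yield
\begin{equation}\label{Trap}
\|\varrho\|_{L^{5/2}}^{5/3}\lesssim\int\varrho\,|\cE_*|\,dx\le2\int\varrho\,|\nabla\psi|\,dx.
\end{equation}
We use this twice, together with the interpolation inequalities
\[
\|\varrho\|_{L^2}\le\|\varrho\|_{L^1}^{1/6}\|\varrho\|_{L^{5/2}}^{5/6},\qquad\|\varrho\|_{L^{5/3}}\le\|\varrho\|_{L^1}^{1/3}\|\varrho\|_{L^{5/2}}^{2/3}.
\]
First, since $\nabla\psi\in L^2$, we get $\|\varrho\|_{L^{5/2}}\lesssim\|\varrho\|_{L^1}^{1/5}$, and so $\|\varrho\|_{L^{5/3}}\lesssim\ell^{-14/15}$. We let $\Lambda\to\infty$ and integrate over $0<\ell\le\|u\|_{L^\infty}$. This shows that $n_u\in L^{5/3}$. By \eqref{Small}, equation \eqref{Ell} has a solution in $W^{2,5/3}\subset L^2$, and at most one solution in $L^2$. Hence $\|\nabla\psi\|_{L^{5/3}}\lesssim\|n_u\|_{L^{5/3}}<\infty$.

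Second, \eqref{Trap} now gives $\|\varrho\|_{L^{5/2}}^{2/3}\lesssim\|\nabla\psi\|_{L^{5/3}}$. So $\|\varrho\|_{L^{5/3}}\lesssim(\varepsilon/\ell)^{2/3}\|n_u\|_{L^{5/3}}$. Integrating in $\ell$ again, we find $\|n_u\|_{L^{5/3}}\lesssim\varepsilon^{2/3}\|n_u\|_{L^{5/3}}$. Therefore $n_u=0$ and $\psi=0$.
\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{ThmFull}]
Let $Q\ge0$ be a bounded continuous function such that $\limsup Q(t_k)\le c$ along every quiet sequence, where $c\ge0$. We claim that $\langle Q\rangle\le c$. Given $\epsilon>0$, there is an integer $k$ such that for all $\lambda\ge k$ and $t\ge0$,
\[
\sum_{b=1}^k\int_{t-b}^{t+b}\mathcal D_{\lambda,b}\,dt'\le\frac1k\quad\Longrightarrow\quad Q(t)\le c+\epsilon.
\]
Indeed, counterexamples for all $k$ would form a quiet sequence. By Markov's inequality,
\[
\langle Q\rangle\le c+\epsilon+k\,\|Q\|_{L^\infty}\sum_{b=1}^k2b\,\langle\mathcal D_{\lambda,b}\rangle.
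\]
We let $\lambda\to\infty$, using Proposition \ref{PropX}, and then $\epsilon\to0$. This proves the claim.

With Lemma \ref{LemStatic}, the claim gives (ii) and $\langle|\xi(t+h)-\xi(t)|\rangle=0$ for all $h>0$. With Lemma \ref{LemDebye} it gives (iv). The quantity in (iii) equals $|\int\nabla\chi_R(x-\xi(t))\cdot\cE\,dx|$, so (iii) follows from \eqref{Screen}. Finally,
\[
|\dot\xi(t)|\le h^{-1}|\xi(t+h)-\xi(t)|+\int_t^{t+h}|\ddot\xi|\,dt'.
\]
By (c), the last term has mean $O(h)$. Letting $h\to0$ proves (i).
\end{proof}

\subsection{The stopping rate}\label{SecRate}
To obtain a rate we use a much narrower beam. It passes so close to the charge that the Coulomb field dominates the work done on it.

\begin{proof}[Proof of Theorem \ref{ThmRough}]
By Proposition \ref{PropEx} and Theorem \ref{ThmFull}, only \eqref{Rate} remains, and we may assume $T$ large. Constants now also depend on the bound in (c). Define $\lambda$ by $\exp(12\lambda^2)=T$, and take
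\[
b=\lambda^{-3/2},\qquad s_1=1/\lambda,\qquad\delta=1,\qquad S=T^{1/2},\qquad I=[t+S,t+S+T],\qquad\theta=\lambda b=\lambda^{-1/2}.
\]
For the Maxwellian, $S\kappa_\lambda\gtrsim\exp(\lambda^2)$. Lemma \ref{LemAxi} gives $\EE\Jf\lesssim1/\lambda$. So by \eqref{Near2} and Lemma \ref{LemWork},
\[
\PP(\cG^c)+\EE\big[\one_\cG\min\{1,\theta\Delta\}\big]\lesssim\lambda^{-1/2}\log\lambda.
\]

Let $u^c=-q\dot\xi\cdot\nabla G_\lambda(x-\xi)$. On $\cG$ we have $\frac d{ds}\big(|V|^2/2+qG(X-\xi)\big)=E\cdot V+u^c$, and $r\ge2/5$ at the ages $\pm s_1$. Hence
\[
\Big|\int_{-s_1}^{s_1}u^c(t_0+s,X)\,ds\Big|\lesssim\Delta+1+\lambda\int_{-s_1}^{s_1}|E|\,ds.
\]
By \eqref{Near2}, the last term has bounded mean on $\cG$.

We replace $X$ by $\overline X$ as in \eqref{MaxF}, now with $N=(\lambda^{-3}+r)^{-3}$. The error is at most $\Jn Z$, where by Lemma \ref{LemNear}
\[
\EE\Jn\lesssim\lambda^{1/2},\qquad\EE[\one_\cG Z]\lesssim\lambda^{-2}\int_{r\le7}\frac N{b+r}\,dx\lesssim\frac{\log\lambda}{\lambda^2b}.
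\]
By the Cauchy-Schwarz inequality,
\[
\EE[\one_\cG\min\{1,\theta\Jn Z\}]\le\EE[\one_\cG(\theta\Jn Z)^{1/2}]\lesssim\lambda^{-1/4}(\log\lambda)^{1/2}.
\]
Altogether,
\begin{equation}\label{Last}
\EE\min\{1,|Y|\}\lesssim\lambda^{-1/5},\qquad Y:=\lambda b\int_{-s_1}^{s_1}u^c(t_0+s,\overline X(s))\,ds.
\end{equation}

Let $y_\perp$ be the part of $y$ orthogonal to $v$, and assume $|y_\perp|\ge b/2$. Then $\overline X(s)-\xi(t_0+s)=y+sv+O(|s|)$ and $|y+sv|\approx b+\lambda|s|$. Since $-\int_\R\nabla G(y+sv)\,ds=y_\perp/(2\pi|v||y_\perp|^2)$, we find
\[
Y=\frac{q\lambda b}{2\pi|v||y_\perp|^2}\ \dot\xi(t_0)\cdot y_\perp+O\Big(\frac1\lambda+\int_{t_0-s_1}^{t_0+s_1}|\ddot\xi|\,dt'\Big).
\]
By (c), the error has mean $O(1/\lambda)$. The main term is bounded, and the law of $(y/b,v/\lambda)$ does not depend on $\lambda$. So the average of its absolute value over $\{|y_\perp|\ge b/2\}$ is comparable to $|\dot\xi(t_0)|$. Now \eqref{Last} gives $T^{-1}\int_I|\dot\xi|\lesssim\lambda^{-1/5}$. Replacing $I$ by $[t,t+T]$ costs $O(S/T)$, and \eqref{Rate} follows.
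\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AW} A. Arroyo-Rabasa and R. Winter. Debye screening for the stationary Vlasov-Poisson equation in interaction with a point charge. \emph{Comm. PDE} 46, 2021.
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot. Landau damping in finite regularity for unconfined systems with screened interactions. \emph{Comm. Pure Appl. Math.} 71, 2018.
\bibitem{BdB} L. Bruneau and S. De Bi\`evre. A Hamiltonian model for linear friction in a homogeneous medium. \emph{Comm. Math. Phys.} 229, 2002.
\bibitem{CMP} S. Caprino, C. Marchioro and M. Pulvirenti. Approach to equilibrium in a microscopic model of friction. \emph{Comm. Math. Phys.} 264, 2006.
\bibitem{DMS} L. Desvillettes, E. Miot and C. Saffirio. Polynomial propagation of moments and global existence for a Vlasov-Poisson system with a point charge. \emph{Ann. Inst. H. Poincar\'e C} 32, 2015.
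\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98, 1989.
\bibitem{EW} V. Enss and R. Weder. The geometrical approach to multidimensional inverse scattering. \emph{J. Math. Phys.} 36, 1995.
\bibitem{FGS} J. Fr\"ohlich, Z. Gang and A. Soffer. Friction in a model of Hamiltonian dynamics. \emph{Comm. Math. Phys.} 315, 2012.
\bibitem{HW} R. M. H\"ofer and R. Winter. A fast point charge interacting with the screened Vlasov-Poisson system. arXiv:2205.00035.
\bibitem{Horst} E. Horst. On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation II. \emph{Math. Methods Appl. Sci.} 4, 1982.
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang and K. Widmayer. Nonlinear Landau damping for the Vlasov-Poisson system in $\R^3$: the Poisson equilibrium. arXiv:2205.04540.
\bibitem{KW} B. Kepka and K. Widmayer. Modified scattering dynamics in the Vlasov-Poisson equation near an attractive point mass. arXiv:2511.04363.
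\bibitem{KSK} A. Komech, H. Spohn and M. Kunze. Long-time asymptotics for a classical particle interacting with a scalar wave field. \emph{Comm. PDE} 22, 1997.
\bibitem{MMP} C. Marchioro, E. Miot and M. Pulvirenti. The Cauchy problem for the 3-D Vlasov-Poisson system with point charges. \emph{Arch. Ration. Mech. Anal.} 201, 2011.
\bibitem{MV} C. Mouhot and C. Villani. On Landau damping. \emph{Acta Math.} 207, 2011.
\bibitem{Max} \emph{Nonlinear Landau damping near a Maxwellian for the Vlasov-Poisson system in $\R^3$.} Preprint, arXiv:2612.46605.
\bibitem{Nov} R. G. Novikov. Small angle scattering and X-ray transform in classical mechanics. \emph{Ark. Mat.} 37, 1999.
\bibitem{PW} B. Pausader and K. Widmayer. Stability of a point charge for the Vlasov-Poisson system: the radial case. \emph{Comm. Math. Phys.} 385, 2021.
\bibitem{PWY} B. Pausader, K. Widmayer and J. Yang. Stability of a point charge for the repulsive Vlasov-Poisson system. arXiv:2207.05644.
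\bibitem{Rein} G. Rein. Non-linear stability for the Vlasov-Poisson system -- the energy-Casimir method. \emph{Math. Methods Appl. Sci.} 17, 1994.
\bibitem{Se1} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e C} 35, 2018.
\bibitem{Se2} D. Serre. Compensated integrability. Applications to the Vlasov-Poisson equation and other models in mathematical physics. \emph{J. Math. Pures Appl.} 127, 2019.
\bibitem{Wang} Z. Wang. Uniform velocity support for the repulsive Vlasov-Poisson system. arXiv:2611.30914.
\end{thebibliography}

\end{document}
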